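\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cost}[1]{[\![#1]\!]}
\begin{document}

\title{Non-equilibrium fluctuations for non-gradient lattice gases in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hydrodynamic limit of non-gradient lattice gases is known since the work of Varadhan, Quastel and Funaki--Uchiyama--Yau. We prove the associated central limit theorem, out of equilibrium, for all one-dimensional exclusion processes with positive, finite range, reflection symmetric rates which are reversible under the Bernoulli measures. It follows from an LlogL bound of order $n^{5/11+\epsilon}$ with respect to local equilibrium.
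\end{abstract}

\section{Introduction}

We study the exclusion process with speed change on $\T_n=\Z/n\Z$. Configurations are $\eta\in\{0,1\}^{\T_n}$ and the generator is $n^2L$, where
\[
Lf=\sum_x c_x\nabla_xf,\qquad \nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta),\qquad c_x=\tau^xc .
\]
Here $\eta^{x,x+1}$ is obtained by exchanging $\eta_x$ and $\eta_{x+1}$, and $\tau$ is the shift, $\tau\eta_0=\eta_1$. Throughout, the rate $c$ is strictly positive, depends only on the $\eta_y$ with $-r_0\le y\le r_0+1$, $y\neq0,1$, and is invariant under the reflection $y\mapsto1-y$. The Bernoulli measures $\nu_\rho$ are then reversible. We write $E_\rho$ and $\|\cdot\|_\rho$ for the expectation and the $L^2$ norm under $\nu_\rho$, and we set $\widetilde f(\rho)=E_\rho f$ and $\chi=\rho(1-\rho)$.

The current through the bond $(0,1)$ is $j=c\,(\eta_0-\eta_1)$. The model is called \emph{gradient} if $j=\tau k-k$ for a local function $k$. This is exceptional; it fails already for $c=1+\eta_{-1}\eta_2$. In general the diffusion coefficient is given by
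\begin{equation}\label{D}
2\chi D(\rho)=\inf_{u\text{ local}}E_\rho[c\,\xi_u^2],\qquad \xi_u=\eta_0-\eta_1+\nabla_0\sum_{x\in\Z}\tau^xu .
\end{equation}
It lies between $\min c$ and $\max c$, and it is $C^\infty$ on $[0,1]$ by a theorem of Bernardin \cite{Ber}. Let $\Phi(\rho)=\int_0^\rho D$. We fix $T>0$ and a smooth profile $\rho_0:\T=\mathbb{R}/\Z\to(0,1)$. The equation
\begin{equation}\label{hydro}
\partial_t\rho_t=\partial_y^2\Phi(\rho_t)
\end{equation}
has a smooth solution with values in $[\min\rho_0,\max\rho_0]$. That it describes the density of particles was proved in \cite{FUY}, by the method of Varadhan \cite{Var} and Quastel \cite{Qua}.

Our subject is the \emph{fluctuation field}
\[
Y^n_t(G)=n^{-1/2}\sum_{x\in\T_n}G(x/n)\big(\eta_x(t)-\rho_t(x/n)\big),\qquad G\in C^\infty(\T).
\]
Its convergence out of equilibrium is a long-standing problem, see \cite[Chapter 11]{KL}. Chang and Yau \cite{CY} proved it for the one-dimensional Ginzburg--Landau model. Jara and Menezes \cite{JM} treated a weakly asymmetric exclusion process in dimension $d\le3$, and Landim and Sethuraman \cite{LS} have recently treated gradient exclusion processes for $d\le3$. All these models are gradient. For non-gradient models the fluctuations are known in equilibrium \cite{Lu,Fun}. Out of equilibrium, the strongest result we know is the law of large numbers with a small algebraic rate, due to Funaki, Gu and Wang \cite{FGW}. We know of no central limit theorem, in any dimension.

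\begin{remark}
The difficulty can be seen heuristically. The drift of $Y^n_t(G)$ is close to $n^{1/2}\sum_xG'(x/n)\tau^xj$. Varadhan's method writes $j$ as a gradient, plus a term $-Lu$, plus a remainder. For the law of large numbers any small remainder will do. For the central limit theorem the remainder must be $o(n^{-1/2})$ in the relevant norm, while $u$ may only depend on about $n^{1/5}$ sites. We shall obtain the error $\ell^{-3+\epsilon}$ with $\ell$ sites.
\end{remark}

We follow the scheme used by Da Prato, Flandoli and R\"ockner \cite{DFR} for the 2D Euler equations under the enstrophy measure. There, a singular quadratic term is rewritten by a symmetry, shown to be exponentially integrable under the invariant measure, and then integrated against densities of class LlogL, a class which the evolution preserves. Here the reflection symmetry removes the slowest terms of the current (Theorem \ref{decay}). What remains is quadratic in the local densities, and is controlled through
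\begin{equation}\label{ent}
\int Vf\,d\pi\le\frac1\theta\Big(\int f\log f\,d\pi+\log\int e^{\theta V}d\pi\Big),\qquad\theta>0,
\end{equation}
valid for every probability density $f$ with respect to a probability measure $\pi$. In hydrodynamics the use of (\ref{ent}) goes back to \cite{GPV,Yau}, and at the level of fluctuations to \cite{CY,JM}. We also borrow the orthogonal expansions of \cite{LOV,Ber}, the compactness method of Avellaneda and Lin \cite{AL}, and the dyadic replacement of Gon\c{c}alves and Jara \cite{GJ}. Caccioppoli inequalities on configuration spaces appear in \cite{GGM,FGW}. The new ingredients are Theorems \ref{decay} and \ref{corrector}.

Let $P_{s,t}G$, $s\le t$, denote the solution of $\partial_sG_s+D(\rho_s)G_s''=0$ with $G_t=G$.

\begin{definition}\label{def}
Let $Y_0$ be a random distribution on $\T$ and $B$ an independent space-time white noise. The linearized fluctuation process starting from $Y_0$ is
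\[
Y_t(G)=Y_0(P_{0,t}G)+\int_0^t\!\!\int_\T\sqrt{2(\chi D)(\rho_s(y))}\,(P_{s,t}G)'(y)\,B(ds,dy).
\]
\end{definition}

Let $\mu^n_t$ be the law of $\eta(t)$, let $\nu^n_t$ be the product measure with densities $\rho_t(x/n)$, and let $H_n(t)=H(\mu^n_t|\nu^n_t)$ be their relative entropy. Section \ref{proofmain} is devoted to the following result.

\begin{theorem}\label{main}
i) For every $\epsilon>0$ there is $C$ such that, for all $n$ and all initial laws,
\[
\sup_{t\le T}H_n(t)\le C\big(H_n(0)+n^{5/11+\epsilon}\big).
\]
ii) Assume that $H_n(0)=o(\sqrt n)$ and that $Y_0^n$ converges in law to $Y_0$ in some space $H^{-q}(\T)$; this is the case for $\mu_0^n=\nu_0^n$. Then $Y^n$ converges in law, in the Skorokhod space $D([0,T];C^\infty(\T)')$, to the process of Definition \ref{def}.
\end{theorem}

The rates need not be close to gradient or monotone, and $T$ is arbitrary. The proof does use the dimension and the reflection symmetry, and we do not expect the exponent $5/11$ to be optimal.

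\section{Definition and properties of the corrected current}\label{corr}

In this section we work on $\Z$, at a constant density $\rho\in(0,1)$. \emph{No constant depends on $\rho$.} For even $r$ let $I_r=(-r/2,r/2]\cap\Z$ and let $\eta^r$ be the density of particles in $I_r$. We denote by $E_I$ the average over the permutations of the sites of an interval $I$. It is a conditional expectation for every $\nu_\rho$. A function $f$ of the sites of $I$ satisfies $E_If=0$ if and only if $\widetilde f\equiv0$.

The functions $\omega_A=\prod_{x\in A}\chi^{-1/2}(\eta_x-\rho)$, with $A\subset\Z$ finite, form an orthonormal basis of $L^2(\nu_\rho)$. We identify $f=\sum_Af(A)\omega_A$ with its coefficients, and call $|A|$ the degree.

\begin{lemma}\label{ens}
i) If $I$ has $2r$ sites and $f$ depends on $r$ of them, then $E_I|f|\le CE_\rho|f|$, where $\rho$ is the density of particles in $I$.

ii) Let $w$ depend on $I_{r_1}$, with $\Var_\rho w\le\sigma^2$ for all $\rho$. For $r\ge r_1$,
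\[
\big\|E_{I_r}w-\widetilde w(\rho)-\widetilde w'(\rho)(\eta^r-\rho)\big\|_\rho\le\sigma r_1/r,\qquad
\big|E_{I_{2r}}w-\widetilde w(\eta^{2r})\big|\le C\sigma r_1/r .
\]
\end{lemma}

\begin{proof}
With $N=2r\rho$, the law of the $r$ sites has density $P(\mathrm{Bin}(r,\rho)=N-i)/P(\mathrm{Bin}(2r,\rho)=N)$ with respect to $\nu_\rho$, where $i$ is their number of particles. This is bounded, because the largest atom of a binomial law is comparable to $(1+\text{variance})^{-1/2}$.

The operator $E_{I_r}$ averages the coefficients of each degree $m$. It therefore multiplies the squared norm of that part of $w$ by at most $\binom{r_1}m/\binom rm\le(r_1/r)^m$. This gives the first bound in (ii). The second follows from the first and (i).
\end{proof}

\bigskip
For $B$ disjoint from $\{x,x+1\}$ put $\partial_xf(B)=f(B\cup\{x+1\})-f(B\cup\{x\})$. Then $\nabla_xf=(\omega_x-\omega_{x+1})\partial_xf$, so that
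\[
E_\rho[g\,(-Lf)]=\sum_x\langle\partial_xg,c_x\partial_xf\rangle .
\]
Multiplication by $\eta_y$ has the matrix $\left(\begin{smallmatrix}\rho&\sqrt\chi\\ \sqrt\chi&1-\rho\end{smallmatrix}\right)$ in the basis $(1,\omega_y)$. Hence $c$ acts on coefficients as a finite symmetric matrix, with spectrum in $[\min c,\max c]$, which is continuous in $\rho$ on the closed interval $[0,1]$.

Let $L_x(A,A')$ be the matrix of $c_x\nabla_x$. An entry vanishes unless $A$ and $A'$ both meet $\{x,x+1\}$ and agree outside $[x-r_0,x+r_0+1]$. The end points of $A$ and $A'$ then differ by at most $2r_0+1$, and they can differ only if an end point of $A$ lies in that window. Consequently, for every $A\ne\emptyset$,
\begin{equation}\label{ends}
\sum_x\sum_{A'}|L_x(A,A')|\,1_{\{(\min A,\max A)\neq(\min A',\max A')\}}\le C .
\end{equation}

Let $\cA$ be the set of nonempty finite subsets of $\Z$ modulo translations, and $\cH=\ell^2(\cA)$. Functions on $\cA$ are seen as translation invariant functions of sets. To a local $f$ we associate $[f](A)=\sum_yf(A+y)$, so that $\langle[f],[g]\rangle=\sum_y\Cov_\rho(f,\tau^yg)$. The matrix of $L$ defines a symmetric operator $\bL$ on the finitely supported elements of $\cH$, with $\bL[f]=[Lf]$ and
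\[
\cE(f,g):=\langle g,-\bL f\rangle=\langle\partial_0g,c\,\partial_0f\rangle .
\]
We write $\cE(f)=\cE(f,f)$, keep the symbol $\bL$ for the Friedrichs extension, and set $\bP_s=e^{s\bL}$. The reflection $A\mapsto-A$ commutes with $\bL$, and $[j]$ is odd under it. Finally, $\|f\|_{[r]}$ is the $\ell^2$ norm of $f$ on the finite set $\{A\in\cA:\diam A\le r\}$.

Fix a Lipschitz function $\vartheta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,2/3]$ and to $0$ on $[3/4,\infty)$, and put $\vartheta_r(A)=\vartheta(\diam A/r)$.

\begin{lemma}\label{high}
For all large $r$ and all functions $f$ on $\cA$,
\begin{equation}\label{cacc}
r\|\partial_0(\vartheta_rf)\|\le C\big(\|f\|_{[r]}+r^2\|\bL f\|_{[r]}\big).
\end{equation}
Moreover, there is $M$ such that, for the same $r$ and $f$,
\begin{equation}\label{highdeg}
\|f1_{|A|>M}\|_{[r/2]}\le2^{-6}\big(\|f\|_{[r]}+r^2\|\bL f\|_{[r]}\big).
\end{equation}
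\end{lemma}

\begin{proof}
By the symmetry of $\bL$,
\[
\cE(\vartheta_rf)=\langle\vartheta_r^2f,-\bL f\rangle+\frac12\sum_{A,A'}\bL(A,A')\big(\vartheta_r(A)-\vartheta_r(A')\big)^2f(A)f(A').
\]
By (\ref{ends}) the last term is at most $Cr^{-2}\|f\|^2_{[r]}$. This proves (\ref{cacc}).

The quantity $\|\partial_0g\|^2$ preserves the degree. On degree $m$ it is the Dirichlet form of the simple exclusion process $A_s$ with $m$ particles, taken modulo translations. Liggett's inequality \cite[Proposition VIII.1.7]{Lig} states that $P_A(A_s\subset J)\le\prod_{x\in A}P_x(X_s\in J)$ for every $J\subset\Z$, where $X$ is the simple random walk.

Fix $\kappa>0$ and let $s=r^2/(2\kappa)$. There is $p=p(\kappa)<1$ such that $P_x(X_s\in J)\le p$ for all $x$, all $r\geq1$ and all intervals $J$ of length $2r$. A set of diameter at most $r$ lies in one of the intervals $[ir,(i+2)r]$, and each point lies in at most three of them. Hence $P_A(\diam A_s\le r)\le3p^{m-1}$, which is at most $1/2$ for $m>M(\kappa)$.

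Let $g$ have degree $m>M(\kappa)$ and be supported by sets of diameter at most $r$. The Schur test gives $\langle g,E_\cdot\, g(A_s)\rangle\le\frac12\|g\|^2$, and therefore $\|\partial_0g\|^2\ge\kappa r^{-2}\|g\|^2$. We apply this to $\vartheta_rf$, with $\kappa$ large, and use (\ref{cacc}).
\end{proof}

\bigskip
The low degrees are treated by homogenization.

\begin{lemma}\label{low}
There is $C_M$ with the following property. For each $\theta\in(0,1/8)$ there is $K$ such that, for $r\ge K$ and every odd $f$,
\[
\|f1_{|A|\le M}\|_{[\theta r]}\le C_M\theta^4\|f\|_{[r]}+Kr^2\|\bL f\|_{[r]} .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}: The constant $C_M$ will be chosen in Step 4. If no $K$ works, there is a sequence with $r\to\infty$, $\rho\to\rho_*\in[0,1]$, and odd functions $f=f_r$ such that
\begin{equation}\label{contra}
\|f\|_{[r]}=1,\qquad r^2\|\bL f\|_{[r]}\to0,\qquad\|f1_{|A|\le M}\|_{[\theta r]}>C_M\theta^4 .
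\end{equation}
We pass to subsequences without mention. A class $\{x_1<\dots<x_m\}$ is described by its gaps $z\in\mathbb{N}^{m-1}$, and one gap can be increased by at most $m$ exclusion jumps. By (\ref{cacc}), the functions $r^{(m-1)/2}(\vartheta_rf)(\lceil rz\rceil)$ on $(0,\infty)^{m-1}$ are bounded in the discrete $H^1$ norm. By Rellich's theorem they converge in $L^2$ to some $F_m\in H^1$, for every $m\geq2$. In particular,
\begin{equation}\label{noconc}
\text{for fixed $m$ and $K'$, the $\ell^2$ norm of $\vartheta_rf$ on $\{|A|=m,\ \min_iz_i\le K'\}$ tends to $0$.}
\end{equation}
We regard $F_m$ as a translation invariant function of $x_1<\dots<x_m$.

\textbf{Step 2}: Fix $m\ge3$. Let $\psi$ be smooth, with compact support in
\[
U=\{y_1<\dots<y_{m-1}:\ y_i\ne0,\ \diam(y\cup\{0\})<1/2\}.
\]
Choose $\delta<1/20$ such that $|y_i|>3\delta$ on this support. For nonempty $A\subset[-2\delta r,2\delta r]$ define
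\[
v_r(A)=r^{(3-m)/2}\sum_{y\in\Z^{m-1}}\psi(y/r)f(A\cup y),
\]
and let $\zeta_r=\partial_0v_r$, extended by zero. By the Cauchy--Schwarz inequality and (\ref{cacc}), $\zeta_r$ is bounded in $\ell^2$. Let $\zeta$ be its weak limit. Let $\mathcal G$ be the closure of the set of all $\partial_0v$, with $v$ finitely supported on $\cA$. Its elements vanish at $\emptyset$. We claim that
\begin{equation}\label{closed}
\zeta-\zeta(\emptyset)\delta_\emptyset\in\mathcal G .
\end{equation}

Since $f$ is translation invariant, shifting $A$ amounts to shifting $\psi$. Thus
\begin{equation}\label{shift}
|v_r(A+1)-v_r(A)|\le C\Big(\sum_yf(A\cup y)^2\Big)^{1/2},
\end{equation}
where $y$ runs over the support of $\psi(\cdot/r)$ and its unit shift. Put $v_r^*(A)=\vartheta_{\delta r}(A)\,v_r(A-\min A)$. This is a finitely supported function on $\cA$.

The sequence $\partial_0v_r^*$ is bounded in $\ell^2$. Indeed it consists of three kinds of terms. The jumps inside $A$ are bounded as for $\zeta_r$. When the leftmost point jumps, there is also a shift, bounded by (\ref{shift}). The cutoff varies by $O(1/r)$, only when an end point jumps, and it multiplies a function of norm $O(r)$. In these sums each set $A\cup y$ occurs at most $m$ times.

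For fixed $B\ne\emptyset$, the difference $\partial_0v^*_r(B)-\zeta_r(B)$ is a finite sum of terms (\ref{shift}) with fixed sets $A$, $|A|\ge2$. These tend to zero by (\ref{noconc}). Hence $\partial_0v_r^*$ converges weakly to $\zeta-\zeta(\emptyset)\delta_\emptyset$, which proves (\ref{closed}).

\textbf{Step 3}: Let $v$ be a finitely supported function of nonempty sets, and set
\[
g_r=r^{(3-m)/2}\sum_y\psi(y/r)\,v\,\omega_y .
\]
Then $\|[g_r]\|\le Cr$, so $\cE(f,[g_r])\to0$ by (\ref{contra}). On the other hand,
\[
\partial_0[g_r]=r^{(3-m)/2}\sum_y\psi(y/r)\,(\partial_0[v])\,\omega_y+e_r .
\]
The error $e_r$ comes from bounded shifts of the argument $y$ of $\psi$. It has $O(r^{m-1})$ coefficients of size $O(r^{(1-m)/2})$, so its norm is bounded. Its product with $c\,\partial_0f$ is $O(1/r)$ by (\ref{cacc}). It follows that $\langle\partial_0[v],c\zeta\rangle=0$, where $c$ now denotes the matrix at $\rho_*$.

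Together with (\ref{closed}), this gives $\zeta=\zeta(\emptyset)\zeta_*$, where $\zeta_*$ is the minimizer of $\langle\zeta,c\zeta\rangle$ on $\delta_\emptyset+\mathcal G$. Therefore
\[
(c\zeta)(\emptyset)=D_*\,\zeta(\emptyset),\qquad D_*=\langle\zeta_*,c\zeta_*\rangle\ge\min c .
\]
As functions of $y/r$, both $r^{(m+1)/2}\partial_0f(y)$ and $r^{(m+1)/2}(c\,\partial_0f)(y)$ are bounded in $L^2(U)$. The first converges weakly to $\partial_{x_i}F_m$, where $i$ is the rank of $0$ in $y\cup\{0\}$. The numbers $\zeta(\emptyset)$ and $(c\zeta)(\emptyset)$ are the integrals of the two weak limits against $\psi$. So the second converges weakly to $D_*\partial_{x_i}F_m$.

\textbf{Step 4}: Let $G$ be smooth and translation invariant on $\{x_1\le\dots\le x_m\}$, supported in $\{x_m-x_1<1/2\}$. It need not vanish on the diagonals. Let $g(A)=r^{(1-m)/2}G(A/r)$ if $|A|=m$, and $g(A)=0$ otherwise. Then $r^2\cE(f,g)\to0$ by (\ref{contra}), and Step 3 gives
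\[
\sum_{i=1}^m\int\partial_{x_i}G\,\partial_{x_i}F_m=0 .
\]
Hence the symmetric extension of $F_m$ is harmonic in $\{x\in\mathbb{R}^m:\sum_ix_i=0,\ \diam x<1/2\}$.

This extension is odd, so its Taylor terms of order $0$ and $2$ at the origin vanish. The linear term is symmetric, hence a multiple of $\sum_ix_i=0$. By the interior estimates for harmonic functions, $|F_m(x)|\le C_m|x|^3$ for $\diam x\le1/8$. The norm of $F_m$ on $\{\diam x\le\theta\}$ is therefore at most $C_m'\theta^{3+(m-1)/2}\le C'_m\theta^4$. An odd function vanishes in degrees $1$ and $2$. Taking $C_M>\sum_{3\le m\le M}C_m'$, we contradict (\ref{contra}).
\end{proof}

\begin{theorem}\label{decay}
For every $\epsilon>0$ one has $\|\bP_s[j]\|\le C_\epsilon\sqrt\chi\,(1+s)^{-2+\epsilon}$ for all $s\geq0$.
\end{theorem}

\begin{proof}
Fix $\gamma\in(2,4)$, and $\theta$ such that $C_M\theta^{4-\gamma}\le1/4$. Let $r_2$ be large, and set $N_a(f)=\sup_{r\ge r_2}r^{-a}\|f\|_{[r]}$. For odd $f\in\cH$ and $r\ge r_2$, Lemmas \ref{high} and \ref{low} give
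\[
\|f\|_{[r]}\le2^{-6}\|f\|_{[2r]}+C_M\theta^4\|f\|_{[r/\theta]}+Cr^2\|\bL f\|_{[r/\theta]} .
\]
Thus $N_a(f)\le\frac12N_a(f)+CN_{a-2}(\bL f)$ for $2\le a\le\gamma$. We use this with $a=\gamma$ and $a=2$, and interpolate $N_{\gamma-2}$ between $N_0$ and $N_2$:
\[
N_\gamma(f)\le CN_{\gamma-2}(\bL f)\le C\|\bL f\|^{2-\gamma/2}\,\|\bL^2f\|^{\gamma/2-1}.
\]
For $f=\bP_sg$, with $g$ odd, the right side is at most $Cs^{-\gamma/2}\|g\|$. The function $[j]$ is odd, is supported in $\{\diam A\le r_2\}$, and has norm at most $C\sqrt\chi$. Hence $|\langle\bP_s[j],g\rangle|\le C\sqrt\chi\,s^{-\gamma/2}\|g\|$.
\end{proof}

\bigskip
In particular $u_\infty=\int_0^\infty\bP_s[j]\,ds$ belongs to $\cH$ and solves $-\bL u_\infty=[j]$. Expanding the square in (\ref{D}) gives $E_\rho[c\,\xi_u^2]=2\chi E_\rho c-4\langle[j],[u]\rangle+2\cE([u])$. Therefore
\begin{equation}\label{GK}
\chi D=\chi E_\rho c-\langle[j],u_\infty\rangle,\qquad E_\rho[c\,\xi_u^2]=2\chi D+2\cE([u]-u_\infty).
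\end{equation}

The expansions above depend on $\rho$. Out of equilibrium we need a single decomposition of the current which is accurate at all densities. We fix a small $\epsilon>0$, and write $a\lesssim b$ for $a\le C_\epsilon\ell^{\kappa\epsilon}b$, with $\kappa$ an absolute constant.

\begin{theorem}\label{corrector}
Let $\ell$ be a large power of $2$. There are a function $u$ on $I_\ell$, functions $k,g$ on $I_{16\ell}$, and a set $\Delta$ of at most $C$ sites, none of them depending on $\rho$, such that
\begin{equation}\label{decomp}
\frac1\ell\sum_{i=0}^{\ell-1}\tau^i(j+Lu-b)=\frac{\tau^\ell k-k}\ell+g,\qquad b=\sum_{x\in\Delta}c_x\nabla_xu .
\end{equation}
Moreover, for all $\rho$:

i) $|u|\le\ell$, $\ \sum_x\|\nabla_xu\|_\rho^2\le C$, and $\|\nabla_xu\|_\rho\le C_q\ell^{-q}$ for $x\in\Delta$ and every $q$;

ii) $0\le E_\rho[c\,\xi_u^2]-2\chi D\lesssim\ell^{-6}$;

iii) $|k|\lesssim1$, $\ \Var_\rho k\lesssim\ell^{-1}$ and $|\widetilde k+\Phi|\lesssim\ell^{-6}$;

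iv) $\widetilde g=0$, $\ |g|\lesssim\ell^{-1}$ and $\|g\|_\rho\lesssim\ell^{-9/2}$.
\end{theorem}

\begin{proof}
\textbf{Step 1}: Let $L_\ell=\sum_{|x|\le\ell/4}c_x\nabla_x$, with semigroup $P_s$, and let $S=\ell^{2-2\epsilon}$. The function $N_+=\sum_{1\le x\le\ell/4+1}\eta_x$ satisfies $L_\ell N_+=j$. Define
\[
u=\frac1S\int_S^{2S}(P_sN_+-N_+)\,ds,\qquad h=j+L_\ell u=\frac1S\int_S^{2S}P_sj\,ds=\frac{P_{2S}N_+-P_SN_+}S .
\]
Then $|u|\le\ell$, $|h|\le\ell/S$ and $\widetilde h=0$. Also $u=\int_0^{2S}\alpha(s)P_sj\,ds$, with $\alpha(s)=\min(1,2-s/S)$. By the spectral theorem, $E_\rho[u(-L_\ell u)]\le E_\rho[N_+(-L_\ell N_+)]\le C$. Let $\Delta$ be the set of $x$ with $\ell/4<|x|\le\ell/4+r_0+2$. Then $h=j+Lu-b$.

We localize by Davies' method of exponential weights. Let $\phi(A)=S^{-1/2}\max_{x\in A}|x|$. By symmetry and (\ref{ends}),
\[
\langle e^\phi v,L_\ell e^{-\phi}v\rangle=\sum_{A,A'}L_\ell(A,A')\cosh\big(\phi(A)-\phi(A')\big)v(A)v(A')\le CS^{-1}\|v\|^2 .
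\]
Hence $\|e^\phi P_sj\|\le C\sqrt\chi$ for $s\le2S$. The part of $P_sj$ carried by the sets not contained in $[-\ell/8,\ell/8]$ thus has norm at most $C\sqrt\chi\,e^{-\ell^\epsilon/8}$. We call such quantities, multiplied by any power of $\ell$, \emph{negligible}. In particular $\nabla_xP_sj$ is negligible for $|x|>\ell/4$, and (i) follows.

\textbf{Step 2}: By Step 1 and Duhamel's formula, $[P_sj]-\bP_s[j]$ is negligible in $\cH$ for $s\le2S$. Theorem \ref{decay} gives
\begin{equation}\label{hsmall}
\|[h]\|\lesssim\ell^{-4},\qquad\|[u]-u_\infty\|\lesssim\ell^{-2}.
\end{equation}
Since $\bL([u]-u_\infty)=[h]+[b]$, property (ii) follows from (\ref{GK}).

Put $\bar h=\sum_{i=0}^{\ell-1}\tau^ih$, so that $|\bar h|\lesssim1$. Let $L'$ be the generator restricted to the bonds of $I_{4\ell}$, and $P'_s$ its semigroup. By Duhamel's formula again, $\bar h$ differs negligibly from the average over $s\in[S,2S]$ of $P'_s\sum_{i<\ell}\tau^ij$. Since $E_\rho[f\tau^ij]=-\frac12E_\rho[\tau^ij\,\nabla_if]$, we have $|E_\rho[f\sum_{i<\ell}\tau^ij]|^2\le C\ell\,E_\rho[f(-L'f)]$ for every $f$. By the spectral theorem,
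\begin{equation}\label{hbar}
\|\bar h\|_\rho\lesssim(\ell/S)^{1/2}\lesssim\ell^{-1/2}.
\end{equation}

\textbf{Step 3}: For a local function $f$ define $p_f$ by
\[
p_f(0)=0,\qquad p_f'(\rho)=\chi^{-1}\sum_xx\Cov_\rho(f,\eta_x).
\]
It is a polynomial, of degree at most the number of sites on which $f$ depends. Up to additive constants, we have
\begin{equation}\label{pf}
p_{\tau f-f}=\widetilde f,\qquad p_f=\widetilde{f^\sharp},\quad\text{where }f^\sharp(A)=\Big(\frac1{|A|}\sum_{x\in A}x\Big)f(A).
\end{equation}
In the second identity the expansion is taken at any fixed density. Both are checked on $f=\omega_A$, for which $\widetilde f(\rho')=((\rho'-\rho)/\sqrt\chi)^{|A|}$.

Let $X=\sum_{x\in I_\ell}x\eta_x$, so that $L_\ell X=\sum_{|x|\le\ell/4}\tau^xj$. We have $E_\rho[Xj]=-\chi E_\rho c$. By Step 1, $\frac d{ds}E_\rho[XP_sj]=\langle[j],\bP_s[j]\rangle+O(\chi\ell^{-q})$ for every $q$. Hence
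\[
\chi p_h'=E_\rho[Xh]=-\chi E_\rho c+\int_0^{2S}\alpha(s)\langle[j],\bP_s[j]\rangle\,ds+O(\chi\ell^{-q}).
\]
Theorem \ref{decay} gives $\langle[j],\bP_s[j]\rangle=\|\bP_{s/2}[j]\|^2\le C\chi s^{-4+2\epsilon}$. By (\ref{GK}) we conclude that $|p_h+\Phi|\lesssim\ell^{-6}$.

\textbf{Step 4}: Let $J'=(\ell/2,5\ell/2]$ and $J=(\ell/2,9\ell/2]$. There is a unique function $w$ of the number of particles in $J'$ with $\widetilde w=p_h$. Define
\[
k=E_J(w-\bar h),\qquad g=\ell^{-1}(\bar h-\tau^\ell k+k).
\]
These functions do not depend on $\rho$. Identity (\ref{decomp}) holds, and $\widetilde k=p_h$, $\widetilde g=0$.

To estimate them, fix $\rho$. In the expansion of $h$, translate each set $A$ so that it starts at the first site of $I_\ell$. This gives
\[
h=g^\rho+\tau k^\rho-k^\rho ,
\]
with $g^\rho$ and $k^\rho$ centered and depending on $I_\ell$. The translates of $g^\rho$ are orthogonal, and $\|g^\rho\|_\rho=\|[h]\|\lesssim\ell^{-4}$. Summing, we get
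\[
\bar h=\bar g^\rho+\tau^\ell k^\rho-k^\rho,\qquad\bar g^\rho=\sum_{i<\ell}\tau^ig^\rho,\qquad\|\bar g^\rho\|_\rho\lesssim\ell^{-7/2}.
\]
As $k^\rho$ and $\tau^\ell k^\rho$ are independent, (\ref{hbar}) gives $\|k^\rho\|_\rho\lesssim\ell^{-1/2}$.

By (\ref{pf}) and the uniqueness of $w$,
\[
w=E_{J'}\tau^\ell k^\rho+e+\text{const},\qquad e=E_{J'}\tau^\ell(g^\rho)^\sharp .
\]
The $\ell$ functions $\tau^{\ell+i}(g^\rho)^\sharp$, $0\le i<\ell$, are orthogonal, have norm at most $\ell\|g^\rho\|_\rho$, and have the same image under $E_{J'}$. Hence $\|e\|_\rho\lesssim\ell^{-7/2}$. Therefore
\[
k=k^\rho+\text{const}+E_J(e-\bar g^\rho),
\]
and the last term has norm $\lesssim\ell^{-7/2}$. This proves the bounds on $\Var_\rho k$ and $\|g\|_\rho$.

We have also shown that $\Var_\rho w\lesssim\ell^{-1}$ for all $\rho$. Lemma \ref{ens}(i), applied to $w-p_h(\rho)$, then gives $|E_Jw|\lesssim1$. Hence $|k|\lesssim1$ and $|g|\lesssim\ell^{-1}$.
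\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We go back to $\T_n$, with $n$ large. Let $\ell$ and $R$ be powers of $2$ within a factor $2$ of $n^{2/11}$ and $n^{7/11}$ respectively. We write $\eta^R_x=\tau^x\eta^R$. Test functions are smooth, and constants depend on finitely many of their derivatives.

\subsection{Replacement of local functions}

For a probability density $f$ with respect to $\nu_{1/2}$, let $E^f$ be the corresponding expectation and $\cD(f)=E_{1/2}[\sqrt f\,(-L\sqrt f)]$. For a local function $z$ define the seminorm
\[
\cost z=\sup_{f}\ \sup_{\|G\|_{C^2}\le1}\frac{\big|\sum_xG(x/n)E^f[\tau^xz]\big|}{1+n\cD(f)} .
\]
It is translation invariant, and $\cost z\le n\sup|z|$.

\begin{lemma}\label{dyn}
If $|z|\le n^{10}$ then, for every initial law,
\[
\E\sup_{t\le T}\Big|\int_0^t\sum_xG_s(x/n)\,\tau^xz(\eta(s))\,ds\Big|\le C\big(\cost z+n^{-1}\big).
\]
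\end{lemma}

\begin{proof}
We may assume $\|G_s\|_{C^2}\le1$ and $\cost z>0$. Call $V_s$ the integrand and take $\theta=n/\cost z$. For the stationary process with law $\nu_{1/2}$, the Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL} gives
\[
\log\E_{\nu_{1/2}}\exp\Big(\pm\theta\int_0^tV_s\,ds\Big)\le\int_0^t\sup_f\big(\theta|E^fV_s|-n^2\cD(f)\big)ds\le Tn .
\]
The law of our process has entropy at most $n\log2$ with respect to the stationary one. We apply (\ref{ent}) to the maximum over a grid of times of mesh $n^{-12}$. Between two times of the grid the integral varies by at most $1/n$.
\end{proof}

\bigskip
The next lemma turns exponential integrability into a bound on $\cost\cdot$. We use the logarithmic Sobolev inequality for simple exclusion \cite{LY}: if $\pi$ is the uniform measure on the configurations of an interval of length $r$ with a given number of particles, every density $f$ satisfies $\int f\log f\,d\pi\le Cr^2\sum_x\int(\nabla_x\sqrt f)^2d\pi$, the sum running over the bonds of the interval.

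\begin{lemma}\label{one}
Let $z$ depend on $I_r$, with $r\le n/4$. Assume $\widetilde z=0$, $\|z\|_\rho\le\sigma$ for all $\rho$, and $E_{I_r}e^{|z|/a}\le3$; the last condition holds if $|z|\le a$. Then
\[
\cost z\lesssim\sigma r^{3/2}+ar^3/n .
\]
\end{lemma}

\begin{proof}
We may assume $\sigma\ge an^{-10}$. Condition $\nu_{1/2}$ on the number of particles in $I_{2r}$ and on the configuration outside, and call $\pi$ the result. Under $\pi$, the variable $z$ is centered, $\int e^{|z|/a}d\pi\le3$, and $\int z^2d\pi\le C\sigma^2$ by Lemma \ref{ens}(i). For $|\theta|\le\epsilon/a$, splitting at $|z|=100a\log n$ gives
\[
\log\int e^{\theta z}d\pi\le\theta^2\int z^2e^{|\theta z|}d\pi\lesssim\theta^2\sigma^2 .
\]
We apply (\ref{ent}) to the conditional density of $f$, optimize in $\theta$, and average over the conditioning. This yields $|E^f\tau^xz|\lesssim\sigma\sqrt{\mathcal S_x}+a\mathcal S_x$, where $\mathcal S_x$ is the averaged conditional entropy in $x+I_{2r}$. The logarithmic Sobolev inequality gives $\sum_x\mathcal S_x\le Cr^3\cD(f)$. Hence
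\[
\sum_x|E^f\tau^xz|\lesssim\sigma r^{3/2}\sqrt{n\cD(f)}+ar^3\cD(f),
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{two}
Let $w$ depend on $I_{r_1}$, where $r_1\le R/2$ is a power of $2$. Assume $|w|\le a$ and $\Var_\rho w\le\sigma^2$ for all $\rho$. Then
\[
\cost{w-\widetilde w(\eta^R)}\lesssim\sigma r_1\big(R^{1/2}+n/R\big)+ar_1R^2/n .
\]
\end{lemma}

\begin{proof}
We may assume $\sigma\le a$. Let $w_r=E_{I_r}w$. Lemma \ref{one} bounds $\cost{w-w_{2r_1}}$, and Lemma \ref{ens}(ii) gives $\cost{w_R-\widetilde w(\eta^R)}\le Cn\sigma r_1/R$. For dyadic $r$ with $2r_1\le r<R$, write
\[
w_r-w_{2r}=\big(w_r-\tfrac12(\tau^{-r/2}+\tau^{r/2})w_r\big)+z_r .
\]
Two summations by parts show that the first term has seminorm at most $ar^2/n$. Next, $\widetilde z_r=0$. The terms of degree $0$ and $1$ cancel in $z_r$, so $\|z_r\|_\rho\le C\sigma r_1/r$ by Lemma \ref{ens}(ii).

It remains to prove exponential integrability. Let $\rho=\eta^{2r}$, and let $\rho\pm\delta$ be the densities of the two halves of $I_{2r}$. We may assume $0<\rho<1$, since $z_r=0$ otherwise. We have
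\[
\Big|\frac{\widetilde w(\rho+\delta)+\widetilde w(\rho-\delta)}2-\widetilde w(\rho)\Big|
=\Big|\sum_{|A|=2,4,\dots}w(A)\Big(\frac\delta{\sqrt\chi}\Big)^{|A|}\Big|\le Ca\,\frac{r_1\delta^2}\chi .
\]
Indeed, this follows from the Cauchy--Schwarz inequality if $r_1\delta^2\le\chi$, and from $|w|\le a$ otherwise. With Lemma \ref{ens}(ii) we obtain
\[
|z_r|\le Ca\,(r_1/r)\,(1+r\delta^2/\chi).
\]
We apply Hoeffding's inequality for sampling without replacement to the positions of the particles or of the holes, whichever are fewer. Their number is at most $4r\chi$. Given $\rho$, the event $r\delta^2/\chi>y$ therefore has probability at most $2e^{-y/2}$.

Thus Lemma \ref{one} applies to $z_r$ with $Car_1/r$ in place of $a$. It gives $\cost{z_r}\lesssim\sigma r_1r^{1/2}+ar_1r^2/n$, and we sum over $r$.
\end{proof}

\subsection{Approximate fields}

Take $u,k,g,b$ from Theorem \ref{corrector} and write $\xi=\xi_u$. For a test function $G$ define
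\[
G^\ell_x=\frac1\ell\sum_{i=0}^{\ell-1}G\Big(\frac{x-i}n\Big),\qquad Z(G)=\sum_xG_x^\ell\eta_x+\sum_x(G^\ell_{x+1}-G^\ell_x)\tau^xu ,
\]
and $Q(G)=n^2\sum_xc_x(\nabla_xZ(G))^2$. Since $|u|\le\ell$,
\begin{equation}\label{Z}
\Big|Z(G)-\sum_xG(x/n)\eta_x\Big|\le C\ell,\qquad|\nabla_xZ(G)|\le C\ell^2/n .
\end{equation}
For two functions of time and configuration, we write $V\approx V'$ if
\[
\E\sup_{t\le T}\Big|\int_0^t(V_s-V_s')(\eta(s))\,ds\Big|\lesssim n^{5/11}.
\]

\begin{lemma}\label{repl}
For every smooth $G:[0,T]\times\T\to\mathbb{R}$ and every initial law,
\[
n^2LZ(G)\approx\sum_xG''(x/n)\,\Phi(\eta_x^R),\qquad Q(G)\approx2\sum_xG'(x/n)^2\,(\chi D)(\eta^R_x).
\]
\end{lemma}

\begin{proof}
We shall use that $n\ell^{-3}$, $\ell^{5/2}$, $\ell^{1/2}n/R$ and $\ell R^2/n$ are all of order $n^{5/11}$, while $(\ell R)^{1/2}$ and $\ell^7/n$ are smaller.

\textbf{Step 1}: Let $G_n(y)=n(G(y+1/n)-G(y))$ and $\bar b=\ell^{-1}\sum_{i<\ell}\tau^ib$. By (\ref{decomp}) and a summation by parts,
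\[
n^2LZ(G)=-\sum_xG''(x/n)\tau^xk+n\sum_xG_n(x/n)\tau^x(g+\bar b)+O(\ell\sup|k|).
\]
Theorem \ref{corrector} and Lemmas \ref{one} and \ref{two} give
\[
n\cost g\lesssim n\ell^{-3}+\ell^2,\qquad
\cost{k+\Phi(\eta^R)}\lesssim\ell^{1/2}(R^{1/2}+n/R)+\ell R^2/n+n\ell^{-6}.
\]

For $y\in\Delta$ let $v=(\nabla_yu)^2$. It is bounded by $4\ell^2$, and its $L^2(\nu_\rho)$ norms are smaller than any power of $1/n$. By Lemma \ref{ens}(i) the same smallness holds for $\sup E_{I_{2\ell}}v$. Hence Lemma \ref{one}, applied to $v-E_{I_{2\ell}}v$, gives $\cost v\lesssim\ell^5/n$. Now $E^f[c_y\nabla_yu]=-\frac12E_{1/2}[c_y\nabla_yu\,\nabla_yf]$, so by the Cauchy--Schwarz inequality
\[
\sum_x\big|E^f\tau^x(c_y\nabla_yu)\big|\le C\Big(\cD(f)\sum_xE^f\tau^xv\Big)^{1/2}\lesssim\frac{\ell^{5/2}}n\big(1+n\cD(f)\big).
\]
Thus $n\cost{\bar b}\lesssim\ell^{5/2}$. The first assertion follows from Lemma \ref{dyn}.

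\textbf{Step 2}: Let $\Xi=1+\sum_y|\nabla_0\tau^yu|$. Then $|\xi|\le\Xi\le C\ell^2$, and $\|\Xi\|_\rho^2\le C\ell$ by Theorem \ref{corrector}(i). Moreover
\[
n\nabla_xZ(G)=G'(x/n)\tau^x\xi+O(\ell/n)\,\tau^x\Xi .
\]
Lemma \ref{ens}(i) gives $E_{I_{8\ell}}\Xi^2\le C\ell$. Applying Lemma \ref{one} to $\Xi^2-E_{I_{8\ell}}\Xi^2$, we get $\cost{\Xi^2}\lesssim n\ell+\ell^4+\ell^7/n\lesssim n\ell$. Therefore
\[
Q(G)\approx\sum_xG'(x/n)^2\tau^xW,\qquad W=c\,\xi^2 .
\]

Let $\ell'$ be a power of $2$ within a factor $2$ of $\sqrt\ell$. Let $\xi'$ be the function $\xi_u$ given by Theorem \ref{corrector} at the scale $\ell'$, so that $|\xi'|\le C\ell$. Property (ii) of that theorem, (\ref{D}) and the parallelogram law give $\|\xi-\xi'\|_\rho\lesssim\ell^{-3/2}$. Put $W'=c\,(\xi')^2$ and $W''=W-W'$. Then
\[
E_\rho W'\lesssim1,\qquad E_\rho|W''|\lesssim\ell^{-3/2},\qquad\|W'\|_\rho+\|W''\|_\rho\lesssim\ell,\qquad|W'|+|W''|\le C\ell^4 .
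\]
By Lemma \ref{ens}(i), the functions $w'=E_{I_{8\ell'}}W'$ and $w''=E_{I_{8\ell}}W''$ satisfy $|w'|\lesssim1$ and $|w''|\lesssim\ell^{-3/2}$. Lemma \ref{one} gives $\cost{W-w'-w''}\lesssim\ell^{5/2}+\ell^7/n$. Lemma \ref{two}, applied to $w'$ and to $w''$ with $\sigma=a$, gives
\[
\cost{w'+w''-\widetilde W(\eta^R)}\lesssim\ell^{1/2}\big(R^{1/2}+n/R+R^2/n\big).
\]
Finally $|\widetilde W-2\chi D|\lesssim\ell^{-6}$, and Lemma \ref{dyn} completes the proof.
\end{proof}

\subsection{The LlogL estimate}

We begin with the exponential integrability of the quadratic term under $\nu^n_t$. By Hoeffding's inequality, the centered variables $X_x=\eta^R_x-\int\eta_x^Rd\nu^n_t$ satisfy $\int e^{RX_x^2}d\nu_t^n\le3$. The sites can be divided into $2R$ classes, in each of which the $X_x$ are independent. H\"older's inequality gives
\[
\log\int\exp\Big(\frac12\sum_xX_x^2\Big)d\nu_t^n\le\frac n{2R}\log3 .
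\]
The mean of $\eta_x^R$ is $\rho_t(x/n)+O(R/n)$. Hence, by (\ref{ent}),
\begin{equation}\label{quad}
\E\sum_x\big(\eta_x^R(t)-\rho_t(x/n)\big)^2\le C\big(H_n(t)+n^{4/11}\big).
\end{equation}

We now apply Yau's method \cite{Yau}. Let $\lambda_t=\log(\rho_t/(1-\rho_t))$, $\Psi_t=Z(\lambda_t)$ and $f_t=d\mu_t^n/d\nu_{1/2}$. By (\ref{Z}), the quantity
\[
K(t)=E_{1/2}[f_t\log f_t]-\E\Psi_t+\sum_x\log\frac{1+e^{\lambda_t(x/n)}}2
\]
differs from $H_n(t)$ by $O(\ell)$. From $L\log v\le Lv/v$ and reversibility,
\[
E_{1/2}\big[f_tL\log(f_te^{-\Psi_t})\big]\le E_{1/2}\big[f_te^{-\Psi_t}Le^{\Psi_t}\big].
\]
Expanding the exponential by means of (\ref{Z}), we obtain
\[
K'(t)\le\E\Big[n^2LZ(\lambda_t)+\Big(\frac12+\frac{C\ell^2}n\Big)Q(\lambda_t)-\sum_x\partial_t\lambda_t(x/n)\big(\eta_x-\rho_t(x/n)\big)\Big]+C\ell .
\]

Lemma \ref{repl} gives $\E\int_0^TQ(\lambda_t)dt\le Cn$, so the term with the factor $\ell^2/n$ contributes $O(\ell^2)$. Since $I_R$ is centered up to half a site, $\eta_x$ can be replaced by $\eta_x^R$ in a sum against a smooth function, with error $O(1+R^2/n)$. By Lemma \ref{repl}, the expression in brackets is thus $\approx\sum_x\Theta(t,x/n,\eta^R_x)$, where
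\[
\Theta(t,y,m)=\lambda_t''\,\Phi(m)+(\lambda_t')^2(\chi D)(m)-\partial_t\lambda_t\,(m-\rho_t).
\]
We have $\rho_t'=\chi(\rho_t)\lambda_t'$. Hence $\Theta(t,y,\rho_t)=(\lambda_t'\Phi(\rho_t))'$, whose sum over $y=x/n$ is $O(1)$. Equation (\ref{hydro}) reads $\partial_t\lambda_t=D(\rho_t)\lambda_t''+(\chi D)'(\rho_t)(\lambda_t')^2$, that is, $\partial_m\Theta=0$ at $m=\rho_t$. Therefore $|\Theta(t,y,m)-\Theta(t,y,\rho_t)|\le C(m-\rho_t)^2$. By (\ref{quad}),
\[
H_n(t)\le H_n(0)+C\int_0^tH_n(s)\,ds+Cn^{5/11+\kappa\epsilon},
\]
with $C$ and $\kappa$ as in the definition of $\lesssim$. Gronwall's lemma proves part (i), since $\epsilon$ is arbitrary.

\subsection{Passage to the limit}

Assume now the hypotheses of part (ii). By part (i), the right side of (\ref{quad}) is $o(\sqrt n)$, uniformly in $t\le T$. For smooth $G$ on $[0,T]\times\T$, consider the martingale
\[
M^n_t(G)=n^{-1/2}\Big(Z(G_t)(\eta(t))-Z(G_0)(\eta(0))-\int_0^t\big(Z(\partial_sG_s)+n^2LZ(G_s)\big)(\eta(s))\,ds\Big).
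\]
By (\ref{hydro}),
\[
\frac d{ds}\sum_x(G_s\rho_s)(x/n)=\sum_x\big(\rho_s\partial_sG_s+G_s''\Phi(\rho_s)\big)(x/n)+O(1).
\]
We subtract this identity and use (\ref{Z}) and Lemma \ref{repl}. Next we expand
\[
\Phi(\eta_x^R)-\Phi(\rho_s)=D(\rho_s)(\eta_x^R-\rho_s)+O\big((\eta^R_x-\rho_s)^2\big).
\]
We bound the last term by (\ref{quad}), and replace $\eta_x^R$ by $\eta_x$ in the linear term as above. The result is
\begin{equation}\label{mart}
Y^n_t(G_t)=Y^n_0(G_0)+\int_0^tY_s^n\big(\partial_sG_s+D(\rho_s)G_s''\big)ds+M^n_t(G)+e^n_t(G),
\end{equation}
where $\E\sup_{t\le T}|e_t^n(G)|\to0$, uniformly for $G$ in bounded sets of smooth functions.

The jumps of $M^n(G)$ are at most $C\ell^2n^{-3/2}$. Its predictable quadratic variation is $n^{-1}\int_0^tQ(G_s)ds$. By Lemma \ref{repl} and (\ref{quad}), this converges in $L^1$ to
\[
\int_0^t\!\!\int_\T2(\chi D)(\rho_s)\,(G_s')^2\,dy\,ds .
\]
By linearity in $G$ and the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, any finite family of the $M^n(G)$ converges in law to the Gaussian martingales $\int_0^t\int_\T\sqrt{2(\chi D)(\rho_s)}\,G'_s\,B(ds,dy)$. The same argument applies if the initial law is multiplied by a continuous function of $Y_0^n$ bounded between two positive constants, and normalized. Hence the convergence holds jointly with $Y^n_0$, and $B$ is independent of $Y_0$.

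\subsubsection{Finite dimensional distributions}

Given $t$ and $G\in C^\infty(\T)$, take $G_s=P_{s,t}G$ for $s\le t$, extended smoothly to $[0,T]$. The integral in (\ref{mart}) vanishes, so
\begin{equation}\label{mild}
Y_t^n(G)=Y_0^n(P_{0,t}G)+M^n_t(P_{\cdot,t}G)+e^n_t(P_{\cdot,t}G).
\end{equation}
Applying this to finitely many pairs $(t,G)$, we obtain the finite dimensional distributions of Definition \ref{def}.

\subsubsection{Tightness}

By Mitoma's criterion \cite{Mit}, it suffices to prove tightness of $Y^n(G)$ for each fixed $G\in C^\infty(\T)$. In (\ref{mart}) only the integral $\int_0^tY^n_s(D(\rho_s)G'')ds$ has to be examined.

By (\ref{mild}), its integrand is a sum of three terms. The first is bounded by $C\|Y_0^n\|_{H^{-q}}$. The second is bounded in $L^2$, and the third tends to zero in $L^1$, both uniformly in $s$. The integral is therefore the sum of a process bounded in probability in $H^1(0,T)$ and of a process which tends to zero uniformly, in probability. Hence it is tight, with continuous limit points. This proves Theorem \ref{main}.

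\end{document}
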